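\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\im}{\mathrm{i}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

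\title{\bf Exact decay and collapse of the high-frequency isolas\\
of Stokes waves in deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the whole unstable spectrum, under longitudinal perturbations, of a deep-water Stokes wave of small but \emph{fixed} amplitude $\e$. Besides the Benjamin--Feir figure eight, it consists of one pair of isolas, possibly reduced to points, for each integer $p\geq2$. We prove that the growth rate of the $p$-th isola is $\frac2T e^{-\kappa p}|\cos(\theta p)+O(p^{-2/3})|$ as $p\to\infty$. Here $T$ is the Lagrangian period of the wave, $e^{-\kappa}\sim\e/(2\log\frac1\e)$ and $\theta\sim\pi/(2\log\frac1\e)$. Because of the oscillating factor, an isola of large index collapses and reopens many times as the amplitude grows, for the first time at $\e\sim2^{-p/2}$. The amplitudes at which some isola is missing form a countable dense set. The proof compares the isolas with the gaps of a Hill operator, and finds two interfering complex turning points beyond the branch point of the Stokes wave.
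\end{abstract}

\tableofcontents

\section{Introduction and main results}

The linear stability of the periodic traveling gravity waves found by Stokes \cite{St} is governed by the $L^2(\bR)$-spectrum of an operator $\cL_\e$ with periodic coefficients, where $\e$ is the amplitude, see \eqref{Le}. Near the origin this spectrum is understood. The instability predicted by Benjamin and Feir \cite{BF} was proved by Bridges--Mielke \cite{BrM} in finite depth and by Nguyen--Strauss \cite{NS} in deep water, and Berti--Maspero--Ventura \cite{BMV1} showed that the unstable eigenvalues draw a figure eight.

Away from the origin, the computations of McLean \cite{Mc} and Deconinck--Oliveras \cite{DO} led to the conjecture that a Stokes wave has infinitely many small closed curves of unstable eigenvalues, the \emph{isolas}, one for each integer $p\geq2$, with sizes decaying exponentially in $p$. Formal expansions are given in \cite{CDT}. The isola $p=2$ was obtained by Hur--Yang \cite{HY} in finite depth and by Berti--Maspero--Ventura \cite{BMV4} in deep water. Berti--Corsi--Maspero--Ventura \cite{BCMV} then constructed the $p$-th isola, of size $\sim\e^p$, for all finite depths outside a discrete set, and proved that its leading coefficient vanishes in the deep-water limit. In these works $p$ is fixed and $\e\to0$.

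The conjecture, however, concerns a fixed wave and $p\to\infty$. In this regime Rodrigues--Sun--Yang \cite{RSY} proved, by an analyticity argument, that a generic finite-depth wave has all the isolas of high index at once. They show that the sizes decay faster than any power of $p$, leave the sharp size open, and expect the set of exceptional waves to be nontrivial. For three-dimensional perturbations, see also \cite{BMR}, He--Cao--Xiao \cite{HCX} found the exponential size of the resonances whose transverse wave number is comparable with $p^2$. The longitudinal resonances lie outside that range.

This paper computes the asymptotic size of the isolas of a fixed small wave in deep water. The result shows that the conjectured picture fails for a dense set of amplitudes.
\\[1mm]
$\bullet$ {\bf Notation:} We set $\delta:=\e^2$ and $L:=\log(1/\e)$. The constants $C$, and those implicit in $O(\cdot)$, depend neither on $\e$ nor on $p$. Those in $O_\e(\cdot)$ do not depend on $p$ and are locally bounded in $\e\in(0,\e_0)$. The threshold $\e_0$ will be decreased finitely many times.

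\begin{teo}[Unstable spectrum and exact decay]\label{thm:main}
There are $\e_0>0$ and continuous functions $\beta_p,y_p:(0,\e_0)\to\bR$, $p\geq2$, with $|\beta_p|\leq(C\e)^{p+2}$ and $y_p=\frac{p^2-1}4(1+O(\e^2))$, such that the following holds for every $\e\in(0,\e_0)$.

\emph{(i)} Outside the imaginary axis, $\sigma_{L^2(\bR)}(\cL_\e)$ coincides with the union of the Benjamin--Feir figure eight, of sets $I_p$, $p\geq2$, and of their complex conjugates. If $\beta_p=0$ then $I_p=\{\im y_p\}$. Otherwise $I_p$ is a simple closed curve around $\im y_p$, symmetric about the imaginary axis, on which
\begin{equation}\label{ellipse}
(\Re\lambda)^2+\frac{\ell^4}{p^2}(\Im\lambda-y_p)^2=\beta_p^2\big(1+O(\e^2/p)\big).
\end{equation}

\emph{(ii)} There are real analytic functions $\kappa(\e),\theta(\e)$ with
\begin{equation}\label{kappatheta}
e^{-\kappa}=\frac{\e}{2L}\big(1+O(1/L)\big),\qquad \theta=\frac{\pi}{2L}\big(1+O(1/L)\big),
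\end{equation}
such that, as $p\to\infty$,
\begin{equation}\label{law}
\beta_p=-\frac2T\,e^{-\kappa p}\Big(\cos(\theta p)+O_\e(p^{-2/3})\Big).
\end{equation}
The constants $T=2\pi+O(\e^2)$ and $\ell=1+O(\e^2)$ are defined in \eqref{tau}--\eqref{xV}.
\end{teo}

\begin{teo}[Collapse of the isolas]\label{thm:collapse}
Let $\cC_p$ be the set of $\e\in(0,\e_0)$ for which $I_p$ is a point.

\emph{(i)} Each $\cC_p$ is finite, and $\bigcup_p\cC_p$ is dense in $(0,\e_0)$. If $0<\e_1<\e_2<\e_0$ and $p$ is large enough, $\cC_p\cap[\e_1,\e_2]$ has at least $\frac p\pi|\theta(\e_2)-\theta(\e_1)|-2$ elements.

\emph{(ii)} For all $p\geq3$ and $\e\in(0,\e_0)$ with $2^p\e^2\leq2$,
\begin{equation}\label{low}
\beta_p=\frac{\sqrt{p^2-1}}{4\,p!}\,\e^{p+2}\Big(1-2^p\e^2+O\Big(\frac{2^p\e^2}{\sqrt p}\Big)\Big).
\end{equation}
In particular $\min\cC_p=2^{-p/2}(1+O(p^{-1/2}))$ as $p\to\infty$.
\end{teo}

Some remarks are in order.\smallskip

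1. By \eqref{ellipse} the growth rate of the $p$-th isola is $|\beta_p|(1+O(\e^2/p))$. Thus for \emph{every} small $\e$ the decay is exponential and no faster: $\limsup_p e^{\kappa p}\max_{I_p}\Re\lambda=2/T$. The number $T$ is the time that a surface particle takes to pass from one crest to the next.

2. The statement that a small wave has an isola at every resonance is true outside a countable set of amplitudes and false on a dense one. In particular, no amplitude threshold independent of $p$ guarantees the presence of the $p$-th isola. The optimal threshold is asymptotic to $2^{-p/2}$.

3. The limits $\e\to0$ and $p\to\infty$ do not commute. The first term of \eqref{low} has the order $\e^{p+2}$ conjectured in \cite{BCMV}, and decays factorially in $p$. It stops being dominant when $2^p\e^2\approx1$, and the true rate \eqref{kappatheta} contains a logarithm of the amplitude. The existence of a closed form for this first term was suggested by the wave interaction formulas of \cite{Hyd}, which are not used in the proof.

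4. For the indices between the ranges of \eqref{low} and \eqref{law} we obtain Theorem \ref{thm:main}(i) and Theorem \ref{thm:hill}, but no explicit asymptotics. Finite depth and large amplitude are not treated.\smallskip

The proof has three steps. First we show that, up to an error $(C\e)^{2p^2/5}$, the $p$-th isola is measured by the $p$-th gap of a self-adjoint Hill operator, whose coefficient $g$ is the effective gravity felt by a surface particle. Then we continue $g$ to complex Lagrangian times. In this variable the branch point of the conformal map is a regular point, and far beyond it $g$ has a long row of zeros. The delicate point is that their heights agree to leading order. An exact symmetry shows that two of them, $\pm\theta+\im\kappa$ in the Liouville variable, are strictly the lowest. Finally, the reflections at these two turning points interfere and produce the cosine in \eqref{law}.

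Several tools come from earlier work. The straightening of the surface flow is used in \cite{PT,RSY}, and the scalar pencil \eqref{pencil} appears in \cite{HCX}; see also \cite{HC} for a spectral comparison in the co-periodic case. Identity \eqref{wu} is the basis of Wu's formulation \cite{Wu}. The continuation of Stokes waves through Bernoulli's law is classical, see \cite{Gra,Lu}. The two-mode reduction of Hill operators follows \cite{KM,Po}. Complex turning points were used for spectral gaps by Grigis \cite{Gri}, and their interference is studied in \cite{JMP}. The finiteness of $\cC_p$ rests on analyticity, as in \cite{RSY}.

\smallskip\noindent{\bf Stokes waves.}
The fluid is two-dimensional, incompressible, irrotational and infinitely deep, and gravity equals one. A $2\pi$-periodic Stokes wave of speed $c$ is described by the conformal map of the lower half-plane onto the fluid. Its boundary values are $z(u)=u+\mathfrak p(u)+\im y(u)$, with $\mathfrak p$ odd and $y$ even. In the moving frame the complex potential is $-cu$, and Bernoulli's law reads
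\begin{equation}\label{bern}
c^2|f|^2=c^2-2y,\qquad f:=\frac1{z_u}=1+\sum_{n\geq1}f_ne^{-\im nu},\quad f_n\in\bR .
\end{equation}
The small waves form a locally unique curve, analytic with values in any Sobolev space, which starts from $f=1$, $c=1$ \cite[Section 2]{BMV1}. We parametrize it by $\e:=-f_1$. This differs by $O(\e^3)$ from the amplitude of \cite{BMV1,BMV4}, which affects none of the formulas above.

\smallskip\noindent{\bf Linearization and Bloch--Floquet decomposition.}
In the good unknown of Alinhac and in the conformal variable, the linearized operator is
\begin{equation}\label{Le}
\cL_\e=\begin{bmatrix}\pa_u\circ b&|D_u|\\-a&b\,\pa_u\end{bmatrix},\qquad
b:=c|f|^2,\qquad a:=\frac{1+b(by_u)_u}{\Re z_u}.
\end{equation}
Here $b,a$ are the functions $1+p_\e$, $1+a_\e$ of \cite[Section 2]{BMV1}, rewritten by means of the identity $c-v_1+\im v_2=cf$ for the surface velocity $(v_1,v_2)$. Let $\cL_{\mu,\e}:=e^{-\im\mu u}\cL_\e e^{\im\mu u}$ act on periodic functions, with domain $H^1$. We use the following known facts.
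\begin{itemize}
\item[(F1)] $\sigma_{L^2(\bR)}(\cL_\e)$ is the union over $\mu\in\bR/\bZ$ of the eigenvalues of $\cL_{\mu,\e}$, and is invariant under conjugation. Each $\sigma(\cL_{\mu,\e})$ is discrete and invariant under $\lambda\mapsto-\bar\lambda$ \cite{BMV1,BCMV}.
\item[(F2)] The multiple eigenvalues of $\cL_{\mu,0}$ with $\Im\lambda\geq0$ are $0$, for $\mu\equiv0$, and $\im\frac{p^2-1}4$, for $\mu\equiv\frac{(p+1)^2}4$, $p\geq2$ \cite[Section 1]{BMV4}.
\item[(F3)] For $(\mu,\e)$ near $(0,0)$, the non-imaginary eigenvalues of $\cL_{\mu,\e}$ in a fixed neighborhood of $0$ are those of the figure eight \cite{BMV1}.
\item[(F4)] For small $\e>0$ there is an isola near $\frac34\im$, with growth rate $\frac{37\sqrt3}{512}\e^4(1+O(\e))$ \cite{BMV4}.
\end{itemize}

\noindent{\bf The Hill operator.}
Define the Lagrangian time $\tau$ and the \emph{effective gravity} $g$ by
\begin{equation}\label{tau}
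T:=\int_0^{2\pi}\frac{\de u}b,\qquad\Omega:=\frac{2\pi}T,\qquad\tau:=\Omega\int_0^u\frac{\de u}b,\qquad g:=\frac a{\Omega b}.
\end{equation}
Write $\langle\cdot\rangle$ for the average in $\tau$, and set
\begin{equation}\label{xV}
\ell:=\langle\sqrt g\rangle,\quad x:=\frac1\ell\int_0^\tau\!\sqrt g\,\de\tau,\quad\Theta:=\frac12\int_0^\tau\! g\,\de\tau,\quad
g^{1/4}\pa_x^2(g^{-1/4})-\frac{\ell^2g}4=:q+V(x),
\end{equation}
where $q$ is a constant and $V$ has zero average in $x$. The potential $V$ is real, even, $2\pi$-periodic and small. On functions with $v(x+2\pi)=(-1)^pv(x)$, the operator $-\pa_x^2+V$ has two eigenvalues near $p^2/4$: one, $E_p^+$, with an even eigenfunction and one, $E_p^-$, with an odd eigenfunction. The \emph{signed half-gap} is $\gamma_p:=\frac12(E_p^+-E_p^-)$.

\begin{teo}\label{thm:hill}
Item (i) of Theorem \ref{thm:main} holds, with $\beta_p,y_p$ as stated there, and
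\begin{equation}\label{compare}
\beta_p=\frac{\Omega}{\sqrt{p^2-\ell^4}}\Big(\gamma_p\big(1+O(\e^2/p)\big)+R_p\Big),\qquad|R_p|\leq(C\e)^{2p^2/5}.
\end{equation}
For $p\geq3$ one also has $|R_p|\leq C\e^{p+4}/p!$.
\end{teo}

Theorem \ref{thm:hill} is proved in Section \ref{sec:red}. Theorems \ref{thm:main} and \ref{thm:collapse} are deduced from it in Section \ref{sec:gaps}.

\section{Analytic continuation of the effective gravity}

Let a dot denote $b\pa_u$. Then $\dot z=c\bar f$, and differentiating $|\dot z|^2=c^2-2y$ gives $\Re\big(\bar{\dot z}(\ddot z+\im)\big)=0$. Hence $\ddot z+\im$ is a real multiple of $\im\dot z$. Comparing imaginary parts with \eqref{Le},
\begin{equation}\label{wu}
\ddot z+\im=\im\frac ab\,\dot z,\qquad\text{that is}\qquad\frac ab=\frac1{c\bar f}-\im b\frac{\bar f_u}{\bar f}.
\end{equation}
The derivative of \eqref{bern} can also be written as
\begin{equation}\label{dbern}
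c\,b_u=c^2(f\bar f)_u=\im\big(1/f-1/\bar f\,\big).
\end{equation}

\begin{lem}\label{lem:F}
The speed $c$ is analytic in $\delta$, and $\bar f=F(\e e^{\im u},\delta)$, where $F(Y,\delta)=1-Y+O(Y^2)$ is holomorphic near the origin of $\bC^2$ and real for real arguments.
\end{lem}
\begin{proof}
The coefficient of $e^{-\im nu}$ in \eqref{dbern} gives
\[
(c^2n-1)f_n=-\big[(f-1)^2/f\big]_n-c^2n\sum_{j\geq1}f_{n+j}f_j ,\qquad n\geq1 .
\]
The right side is at least quadratic in $f-1$. By induction on $N$, the term of order $\e^N$ of $f$ has no harmonic $n>N$. Thus $\e^{-n}f_n$ is holomorphic in a fixed disc $|\e|\leq r$, where it is bounded by $Cr^{-n}$ by the maximum principle. By uniqueness, $\e\mapsto-\e$ is the translation by $\pi$. So $\e^{-n}f_n$ and $c$ are even in $\e$.
\end{proof}

We omit the argument $\delta$ of $F$, and set
\[
Y:=\e e^{\im u},\quad U:=\frac{\de u}{\de\tau}=\frac b\Omega,\quad\zeta:=\e e^{-\im\tau},\quad\zeta^*:=\e e^{\im\tau},\quad c_1:=\frac1{c\Omega},\quad c_2:=\frac1{\Omega^2}.
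\]
Since $1/f=c\bar f/b$, identities \eqref{wu}--\eqref{dbern} become an autonomous system:
\begin{equation}\label{ode}
\im\pa_\tau Y=-UY,\qquad\im\pa_\tau U=\frac{c_1U}{F(Y)}-c_2F(Y),\qquad g=\frac{c_1+UYF'(Y)}{F(Y)}.
\end{equation}

\begin{lem}\label{lem:small}
The functions $U$, $Y/\zeta^*$, $g$ are convergent power series in $(\zeta,\zeta^*)$, with coefficients independent of $\e$, and
\begin{equation}\label{limit}
U=1-\zeta,\qquad Y/\zeta^*=e^\zeta,\qquad g=1\qquad\text{on }\{\zeta^*=0\}.
\end{equation}
The constants $\Omega,\ell,\langle g\rangle,c_1,c_2,-4q$ are $1+O(\delta)$. There is $r_0\in(0,\frac12)$ such that the series converge, with $g=1+O(\delta)$, for $|\zeta|,|\zeta^*|\leq3r_0$ and such that, with $\rho:=\e/r_0$,
\begin{equation}\label{strip}
|\tau-u|,\ |x-u|,\ |\Theta-\tfrac12\langle g\rangle u|\leq1\ \text{ for }|\Im u|\leq\log\tfrac1\rho,\qquad\sum_n|\hat V_n|(e/\rho)^{|n|}\leq C\delta .
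\end{equation}
\end{lem}
\begin{proof}
Put $X:=\e e^{-\im u}$, so that $\delta=XY$. By Lemma \ref{lem:F}, $b=cF(X)F(Y)=1-X-Y+\dots$ is a convergent series in $(X,Y)$. Averaging such a series in $u$ retains the powers of $XY$. Taking the zero-average primitive of the rest divides $X^jY^n$ by $\im(n-j)$. Both operations preserve convergence. Hence $\Omega$ is analytic in $\delta$, and $\tau-u$ is a convergent series vanishing at the origin. So $(X,Y)\mapsto(\zeta,\zeta^*)$ is a holomorphic change of variables tangent to the identity, with $\zeta\zeta^*=\delta$.

In the new variables $\im\pa_\tau=\zeta\pa_\zeta-\zeta^*\pa_{\zeta^*}$. On $\zeta^*=0$ we have $Y=\delta=0$, and \eqref{ode} reduces to $\zeta\pa_\zeta U=U-1$, $\zeta\pa_\zeta\log(Y/\zeta^*)=1-U$, $g=1$. With the linear terms of $b$ this gives \eqref{limit}. As $g$ is even in $\tau$, it also equals $1$ on $\zeta=0$. Therefore $g-1$ is $\delta$ times a convergent series. The same is then true of $x-\tau$ and $\Theta-\frac12\langle g\rangle\tau$, and of $q+V+\frac14$ in the variables $\e e^{\mp\im x}$. The remaining claims follow by taking $r_0$ small.
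\end{proof}

From now on $\zeta^*=\delta/\zeta$, and periodic functions of $\tau$ are regarded as functions of $\zeta$.

\begin{prop}\label{prop:cont}
Fix $K\geq0$. For $\e$ small, depending on $K$, the functions $Y,U,g$ extend holomorphically to $\e\leq|\zeta|\leq2L+K$. For $R:=|\zeta|\geq r_0$ one has, with constants independent of $K$,
\begin{equation}\label{gexp}
U=1-\zeta+O\Big(\frac{\delta e^R}R\Big),\quad\zeta Y=\delta e^\zeta\Big(1+O\Big(\frac{\delta e^R}{R^2}\Big)\Big),\quad g=c_1+\delta e^\zeta+O\Big(\frac{\delta^2e^{2R}}R\Big).
\end{equation}
\end{prop}
\begin{proof}
Write $U=1-\zeta+e_1$ and $\zeta Y=\delta e^{\zeta+e_2}$. By \eqref{limit}, $e_1,e_2=O(\delta)$ on $|\zeta|=r_0$. System \eqref{ode} becomes
\[
\frac{\de}{\de\zeta}\frac{e_1}\zeta=\frac h{\zeta^2},\qquad\frac{\de e_2}{\de\zeta}=-\frac{e_1}\zeta,\qquad h:=\Big(\frac{c_1}F-1\Big)U-(c_2F-1).
\]
We integrate along rays. The quantity $\delta e^R/R$ tends to zero with $\e$, uniformly on $[r_0,2L+K]$. As long as $|e_1|,|e_2|\leq1$, we have $|Y|\leq C\delta e^R/R$, so that $F(Y)$ is defined, and $|h|\leq CR(\delta+|Y|)\leq C\delta e^R$. Since $\int_{r_0}^Re^ss^{-2}\de s\leq Ce^R/R^2$, we get $|e_1|\leq C\delta e^R/R$ and $|e_2|\leq C\delta e^R/R^2$. Both bounds are smaller than $\frac12$, so the solution continues up to $R=2L+K$. Finally $g=c_1+(c_1-U)Y+O(R|Y|^2)$ and $c_1-U=\zeta+O(\delta e^R/R)$.
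\end{proof}

\section{Reduction to a $2\times2$ matrix and instability criterion}\label{sec:red}

Fix $p\geq2$ and let $\bZ_p:=\frac p2+\bZ$. We identify $v(x)=\sum_{m\in\bZ_p}v_me^{\im mx}$ with its sequence of coefficients. To $(\omega,\xi)\in\bC^2$ we associate
\[
k:=\xi-\omega-\tfrac12\langle g\rangle,\qquad E:=\ell^2\omega-q ,
\]
and we use either pair as coordinates. At $\e=0$ the $p$-th collision in (F2) corresponds to $(k,E)=(0,\frac{p^2}4)$, that is $\omega=\frac{p^2-1}4$, $\xi=\frac{p^2+1}4$. Define the operator $S$ by
\begin{equation}\label{S}
\psi_v:=g^{1/4}e^{\im(\omega\tau+\Theta+kx)}v(x)=\sum_{j\in\bZ_p}(Sv)_j\,e^{\im(\xi+j)u}.
\end{equation}
Given a real number $N$, called the \emph{cut}, let $J:=\{j\in\bZ_p:j<-N\}$ and
\begin{equation}\label{A}
\cA:=d+V+\cN,\qquad\cN:=S^\top\nu S,\qquad d_m:=(m+k)^2-E,\qquad\nu_j:=2\ell(\xi+j)\mathbf 1_J(j),
\end{equation}
where $d,\nu$ are diagonal. The matrix $\cA$ is symmetric and holomorphic in $(k,E)$. It is real for real $(k,E)$, because $g,V$ are even and $\tau,\Theta,x$ are odd in $u$.

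\begin{lem}\label{lem:equiv}
Let $\xi$ be real and $\mu\equiv\xi+\frac p2$ mod $1$. Then $\im\Omega\omega$ is an eigenvalue of $\cL_{\mu,\e}$ if and only if $\cA$, with the cut $N=\xi$, has a nontrivial kernel in $H^2$.
\end{lem}
\begin{proof}
Let $(\eta,\psi)$ be a Bloch function of exponent $\mu$, and $D:=-\im\pa_\tau=UD_u$. The second row of the eigenvalue equation says that $b\eta=-\im g^{-1}(\omega-D)\psi$. The first row then becomes
\begin{equation}\label{pencil}
(\omega-D)g^{-1}(\omega-D)\psi-D\psi+2UD_u\Pi_-\psi=0,
\end{equation}
where $\Pi_-$ projects on the negative wave numbers in $u$. Every such $\psi$ is a $\psi_v$. Conjugation by $e^{\im(\omega\tau+\Theta)}$ turns the first two terms into $H-\omega$, where
\begin{equation}\label{H}
H:=Dg^{-1}D-\frac g4,\qquad g^{-1/4}Hg^{1/4}=\ell^{-2}\big(-\pa_x^2+q+V\big).
\end{equation}
So these two terms equal $\ell^{-2}\psi_{(d+V)v}$. Pair \eqref{pencil} with $\psi_w$ through the bilinear form $\langle\psi_w(-\tau)\psi(\tau)\rangle$. Since $\langle\psi_w(-\tau)\psi_v(\tau)\rangle=\ell\,w^\top v$ and $U\de\tau=\de u$, the result is $\ell^{-1}w^\top\cA v$.
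\end{proof}

We shall fix a large integer $p_0$ and then a small $\sigma>0$. Put $\sigma_p:=1$ for $p\geq p_0$ and $\sigma_p:=\sigma$ for $p<p_0$, and define the convex sets
\begin{align*}
\cZ_p&:=\{|k|\leq0.26\,\sigma_p,\ |\Re E-\tfrac{p^2}4|\leq0.51\,\sigma_pp,\ |\Im E|\leq\tfrac12\sigma_p\},\\
\cZ_p^+&:=\{|k|\leq0.3\,\sigma_p,\ |\Re E-\tfrac{p^2}4|\leq0.6\,\sigma_pp,\ |\Im E|\leq\sigma_p\}.
\end{align*}
On $\cZ_p^+$ one has
\begin{equation}\label{dm}
|d_m|\geq\tfrac1{20}\big|m^2-\tfrac{p^2}4\big|\geq\tfrac1{20}(p-1)\qquad\text{for }|m|\neq\tfrac p2 .
\end{equation}
A cut is \emph{admissible} if $|N-\frac{p^2}4|\leq\frac{p^2}{40}$ when $p\geq p_0$, and if $|N-\frac{p^2+1}4|\leq\frac18$ when $p<p_0$. At the points of $\cZ_p^+$ where $\xi$ is real, $N=\xi$ is admissible. For an admissible cut every $j\in J$ satisfies
\begin{equation}\label{jJ}
-j\geq\tfrac9{40}p^2\ \text{ if }p\geq p_0,\qquad-j\geq\max\big\{\tfrac{p^2+1}4,\tfrac p2+1\big\}\ \text{ if }p<p_0 .
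\end{equation}
The second bound holds because $\frac{p^2+1}4+j\in\frac14\bZ$ and $\frac{p^2+1}4>\frac p2$. Let $Q$ be the projector on the modes $|m|\neq\frac p2$, and $\Sigma:=|\nu|^{1/2}S$. Note that $|w^\top\cN v|\leq\|\Sigma w\|\|\Sigma v\|$.

\begin{lem}\label{lem:S}
One can fix $p_0$ and $\sigma$ so that, on $\cZ_p^+$ and for all admissible cuts:

\emph{(a)} if $m\in\bZ_p$ and $e^{-\im mx}v$ is holomorphic and bounded by $1$ for $|\Im x|\leq\log(e/\rho)$, then $|(Sv)_j|\leq C^{p^2}e^{|m|}\rho^{m-j}$;

\emph{(b)} if $v=Qv$, then $\|\Sigma v\|^2\leq\frac34\sum_m|d_m||v_m|^2$.
\end{lem}
\begin{proof}
(a) The number $(Sv)_j$ is the average in $u$ of
\[
g^{1/4}\exp\big(\im[\omega(\tau-u)+\Theta-\tfrac12\langle g\rangle u+(k+m)(x-u)]\big)\,(e^{-\im mx}v)\,e^{\im(m-j)u}.
\]
Move the contour to $\Im u=\log(1/\rho)$, and use \eqref{strip} and $|\omega|\leq Cp^2$.

(b) Let $p\geq p_0$. Split $v=v^\flat+v^\sharp$, where $v^\flat$ contains the modes $|m|\leq p^2/8$. For these modes and $j\in J$ we have $m-j\geq p^2/10$, so (a) gives $|\Sigma_{jm}|\leq(C\rho)^{m-j}$. Hence $\|\Sigma v^\flat\|\leq Cp(C\rho)^{p^2/10}\|v^\flat\|$. Next, $\Im\omega$ is bounded on $\cZ_p^+$. So $S$ is a change of variable followed by multiplication by a bounded function with derivative $O(p^2)$. Therefore
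\[
\|\Sigma v^\sharp\|^2\leq C\|v^\sharp\|\big(p^2\|v^\sharp\|+\|\pa_xv^\sharp\|\big)\leq Cp^{-2}\|\pa_xv^\sharp\|^2\leq Cp^{-2}\sum|d_m||v_m|^2 .
\]
These constants do not depend on $p_0$, and (b) follows for $p_0$ large.

Let $p<p_0$. At $\e=0$ and $(k,E)=(0,\frac{p^2}4)$ we have $S=\mathrm{Id}$. For $j\in J$ and $t:=-(\xi+j)\geq0$ we find $|\nu_j|=2t$ and $d_j=(t+\omega)^2+t\geq(4\omega+1)t\geq4t$. Thus (b) holds there with constant $\frac12$. As $\e\to0$, $S-\mathrm{Id}$ is bounded on $H^1$ and tends to zero from $H^1$ to $L^2$, hence from $H^1$ to $H^{1/2}$. So (b) holds for $\sigma$ and $\e$ small.
\end{proof}

\begin{lem}\label{lem:loc}
Every non-imaginary eigenvalue of $\cL_{\mu,\e}$ with $\Im\lambda\geq0$ either lies on the figure eight, or equals $\im\Omega\omega$ with $(\omega,\xi)\in\cZ_p$, $\xi$ real and $\mu\equiv\xi+\frac p2$, for some $p\geq2$.
\end{lem}
\begin{proof}
We first show that $|\Re\lambda|\leq C\e$. For an eigenfunction let $\mathcal E:=\int(\bar\psi|D_u|\psi+a|\eta|^2)\,\de u$, which is positive if $\lambda\neq0$. The equations give
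\[
\Re\lambda\;\mathcal E=\Re\int b\psi_u\overline{|D_u|\psi}\,\de u-\frac12\int\Big(\frac ab\Big)_u|b\eta|^2\de u .
\]
In the first term only pairs of wave numbers $j>0>j'$ contribute. Since $2\sqrt{|jj'|}\leq j-j'$, this term is at most $C\sum_n|n\hat b_n|\,\mathcal E\leq C\e\mathcal E$. The second term is also $O(\e)\mathcal E$.

If $\Re\omega\geq p_0^2$, choose $\xi\in\mu+\frac12\bZ$ with $|\Re k|\leq\frac14$. This fixes the parity of $p$. Choose $p$ of that parity with $|\sqrt{\Re E}-\frac p2|\leq\frac12$. Then $p\geq p_0$ and $(k,E)\in\cZ_p$.

For bounded $\omega$, consider non-imaginary eigenvalues $\lambda_n\to\lambda$ with $\e_n\to0$ and $\mu_n\to\mu$. The distinct eigenvalues $\lambda_n$ and $-\bar\lambda_n$ have the same limit. By continuity of finite systems of eigenvalues \cite[IV, \S3]{Ka}, $\lambda$ is a multiple eigenvalue of $\cL_{\mu,0}$. We conclude by compactness, (F2) and (F3).
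\end{proof}

Write $d_\pm:=d_{\pm p/2}$, let $\mathbf e_\pm$ be the corresponding basis vectors, and set
\[
\varpi:=\sum_{j\in J}|\xi+j|\,\rho^{-2j}.
\]
By \eqref{jJ},
\begin{equation}\label{varpi}
\varpi\leq Cp^2\rho^{9p^2/20}\ \text{ if }p\geq p_0,\qquad\varpi\leq C\rho^{\max\{(p^2+1)/2,\,p+2\}}\ \text{ if }p<p_0 .
\end{equation}

\begin{lem}[Reduced matrix]\label{lem:M}
On $\cZ_p^+$, and for any admissible cut, the kernels of $\cA$ and of $d+V$ are isomorphic respectively to those of
\[
M=\begin{pmatrix}d_++\alpha_+&B\\B&d_-+\alpha_-\end{pmatrix},\qquad M^0=\begin{pmatrix}d_++\alpha^0_+&B^0\\B^0&d_-+\alpha^0_-\end{pmatrix}.
\]
The functions $\alpha_\pm,\alpha_\pm^0,B,B^0$ are holomorphic, real for real $(k,E)$, and $O(\delta/p)$. Moreover
\begin{equation}\label{MM0}
|B^0|\leq C\delta\rho^p,\qquad|B-B^0|\leq C^{p^2}\varpi,\qquad|\alpha_\pm-\alpha_\pm^0|\leq C^{p^2}\rho^{-p}\varpi .
\end{equation}
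\end{lem}
\begin{proof}
Let $\phi_\pm:=\mathbf e_\pm-(Q(d+V)Q)^{-1}QV\mathbf e_\pm$. In the space $\ell^1$ with weight $(e/\rho)^{|m\mp p/2|}$, the norms of $V$ and $d^{-1}Q$ are $O(\delta)$ and $O(1/p)$, by \eqref{strip} and \eqref{dm}. So $\phi_\pm-\mathbf e_\pm=O(\delta/p)$ in that space. With $\phi:=(\phi_+,\phi_-)$, the Schur complement of $d+V$ is $M^0=\phi^\top(d+V)\phi=(\mathbf e_+,\mathbf e_-)^\top(d+V)\phi$. As $\hat V_0=0$, we get $\alpha_\pm^0=O(\delta^2/p)$ and the bound on $B^0$.

By Lemma \ref{lem:S}(b), $|d|^{-1/2}Q\cA Q|d|^{-1/2}$ differs from a unitary operator by at most $\frac34+C\delta$. Hence $Q\cA Q$ is invertible and $\|\Sigma Q(Q\cA Q)^{-1}Q\Sigma^\top\|\leq C$. Kernel elements in $H^1$ lie in $H^2$, since $\cN$ maps $H^1$ to $L^2$. Because $Q(d+V)\phi=0$, the Schur complement of $\cA$ is
\begin{equation}\label{schur}
M=M^0+\phi^\top\cN\phi-\phi^\top\cN Q(Q\cA Q)^{-1}Q\cN\phi .
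\end{equation}
By Lemma \ref{lem:S}(a), $\|\Sigma\phi_\pm\|^2\leq C^{p^2}\rho^{\pm p}\varpi$. This proves \eqref{MM0}, and $C^{p^2}\rho^{-p}\varpi=O(\delta/p)$ by \eqref{varpi}.
\end{proof}

By Cauchy's estimates the functions $\alpha_\pm,\alpha_\pm^0,B,B^0$ have Lipschitz constant at most
\[
\eta_p:=C\delta/p
\]
on $\cZ_p$. For real $\xi$, we call \emph{physical} the matrix $M$ computed with $N=\xi$. When $\xi$ crosses a value $-j$ the set $J$ changes by one index, at which $\nu_j=0$. So the physical matrix is continuous. It is holomorphic in $\omega$ for each real $\xi$, and it obeys the same Lipschitz bounds.

For the physical matrix, as well as for each fixed cut, the diagonal entries $s_\pm:=d_\pm+\alpha_\pm$ both vanish if and only if
\begin{equation}\label{cross}
k=\frac{\alpha_--\alpha_+}{2p},\qquad E=\frac{p^2}4+k^2+\frac{\alpha_++\alpha_-}2 .
\end{equation}
By the contraction principle there is exactly one real solution $(k_p,E_p)$ in $\cZ_p$, and it is $O(\eta_p)$-close to $(0,\frac{p^2}4)$. Let $(\omega_p,\xi_p)$ be the same point in the other coordinates. For the physical matrix we define
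\begin{equation}\label{defbeta}
B_p:=B(k_p,E_p),\qquad\beta_p:=\frac{\Omega B_p}{\sqrt{p^2-\ell^4}},\qquad y_p:=\Omega\omega_p .
\end{equation}
For a fixed cut $N$ we denote the corresponding quantity by $\beta_p^N$. Thus $\beta_p=\beta_p^N$ for $N=\xi_p$.

\begin{prop}[Instability criterion]\label{prop:crit}
Consider the zeros of the physical determinant in $\cZ_p$ with $\xi$ real and $\omega$ not real. If $B_p=0$ there are none. If $B_p\neq0$, the corresponding points $\lambda=\im\Omega\omega$, together with two points of $\im\bR$, form a curve $I_p$ as in Theorem \ref{thm:main}(i).
\end{prop}
\begin{proof}
Let $Mw=0$, with $w=(w_+,w_-)\neq0$ and $t:=\Im\omega\neq0$. We have $\Im d_\pm=-t(\pm p+2\Re k+\ell^2)$, while $\Im\alpha_\pm$ and $\Im B$ are $O(\eta_p|t|)$. So $\Im(\bar w^\top Mw)=0$ gives
\[
(p+2\Re k+\ell^2)|w_+|^2-(p-2\Re k-\ell^2)|w_-|^2=O(\eta_p)|w|^2 .
\]
Since $2|k|+\ell^2\leq\frac45p$, the numbers $|w_\pm|$ are comparable, and therefore $|s_\pm|\leq C|B|$. Let $\Delta:=p|k-k_p|+|E-E_p|$. From
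\[
s_+-s_-=2p(k-k_p)+O(\eta_p\Delta),\qquad s_++s_-=2(k^2-k_p^2)-2(E-E_p)+O(\eta_p\Delta)
\]
we get $\Delta\leq C|B|\leq C|B_p|+C\eta_p\Delta$. Hence $\Delta\leq C|B_p|$. If $B_p=0$ this contradicts $t\neq0$.

If $B_p\neq0$, set
\[
\sX:=\frac{p(k-k_p)}{|B_p|}\in\bC,\quad\sY:=\frac{\ell^2(\xi-\xi_p)}{|B_p|}\in\bR,\quad r:=\frac{\ell^2}p\leq0.6,\quad\text{so that}\quad\omega-\omega_p=\frac{|B_p|}{\ell^2}(\sY-r\sX).
\]
We have just shown that it suffices to consider bounded $(\sX,\sY)$. There
\[
B_p^{-2}\det M=(\sY-r\sX)^2-\sX^2-1+e_0(\sX,\sY),
\]
where $e_0$ is holomorphic in $\sX$, real for real $\sX$, and $O(\eta_p)$ in Lipschitz norm. By Rouch\'e's theorem there are exactly two zeros in a large fixed disc. Expressing their sum and the sum of their squares as contour integrals, we find
\[
\sX=-\frac{r\sY}{1-r^2}+e_1(\sY)\pm\frac{\sqrt{\sY^2-(1-r^2)+e_2(\sY)}}{1-r^2},
\]
with $e_1,e_2$ real and $O(\eta_p)$ in Lipschitz norm. The radicand is negative exactly on an interval with endpoints $\pm\sqrt{1-r^2}+O(\eta_p)$. On this interval $P:=\Re(\sY-r\sX)=\sY/(1-r^2)-re_1(\sY)$ is strictly increasing and changes sign. So the two zeros describe a simple closed curve, on which $P^2+(\Im\sX)^2=(1-r^2)^{-1}+O(\eta_p)$. Since $\Re\lambda=\Omega|B_p|\Im\sX/p$ and $\Im\lambda-y_p=\Omega|B_p|P/\ell^2$, this is \eqref{ellipse}.
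\end{proof}

\begin{lem}\label{lem:an}
For each admissible cut, $\beta_p^N$ is real analytic in $\e\in(0,\e_0)$. The functions $\beta_p$ and $y_p$ are continuous.
\end{lem}
\begin{proof}
The functions $u,\tau,g,V$ are jointly analytic in $(x,\e)$. By \eqref{S} and the proof of Lemma \ref{lem:equiv}, $\cN$ is a product of differential operators of order at most one, with coefficients analytic in all the parameters, and of the projector on the non-positive harmonics in $u$, written in the variable $x$. Up to a multiple of the identity and a rank-one term, this projector is a multiple of the singular integral with kernel $u_x(x')\cot\frac12(u(x)-u(x'))$. This kernel differs from $\cot\frac12(x-x')$ by a function analytic in $(x,x',\e)$. Hence $\cA:H^2\to L^2$ is analytic in $(k,E,\e)$, and so are $M$ and the solution of \eqref{cross}. The physical matrix is glued continuously from finitely many of these matrices, so its fixed point is continuous in $\e$.
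\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hill}]
The description of the spectrum follows from (F1), Lemmata \ref{lem:equiv}, \ref{lem:loc}, \ref{lem:M} and Proposition \ref{prop:crit}. The stated properties of $y_p$ and $\beta_p$ follow from \eqref{varpi}, \eqref{MM0}, \eqref{defbeta} and Lemma \ref{lem:an}.

At $k=0$ the symmetry $m\mapsto-m$ gives $\alpha_+^0=\alpha_-^0=:\alpha^0$. So the solution of \eqref{cross} for $M^0$ is a point $(0,E_*)$, and $E_p^\pm$ solves $E=\frac{p^2}4+\alpha^0\pm B^0$. Thus $E_p^\pm-E_*=\pm B^0(0,E_*)(1+O(\eta_p))$, whence $B^0(0,E_*)=\gamma_p(1+O(\eta_p))$. Comparing the two contractions and using \eqref{MM0},
\[
|k_p|+|E_p-E_*|\leq C^{p^2}\rho^{-p}\varpi,
\]
with $\varpi$ evaluated at $\xi_p$. Since $B^0$ has Lipschitz constant $C\delta\rho^p$, the difference $R_p:=B_p-B^0(0,E_*)$ satisfies $|R_p|\leq C^{p^2}\varpi$. By \eqref{varpi} this is at most $(C\e)^{2p^2/5}$, and at most $C\e^{p+4}/p!$ when $p\geq4$. For $p=3$ we have $\xi_3=\frac52+O(\delta)$, so that $\varpi\leq|\xi_3-\frac52|\rho^5+C\rho^7\leq C\e^7$.
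\end{proof}

The same argument proves \eqref{compare}, with both bounds on $R_p$, for every $\beta_p^N$.

\section{Turning points}

The potential $V$ is singular at the zeros of $g$. In this section we find those which are closest to the real axis in the variable $x$.

\begin{prop}\label{prop:tp}
There are real analytic functions $\kappa(\e),\theta(\e)$ satisfying \eqref{kappatheta} such that $V$ extends holomorphically to $0\leq\Im x<\kappa$. With $x_\pm:=\pm\theta+\im\kappa$ one has, in this strip and for $|\Re x|\leq\pi$,
\begin{equation}\label{Vsing}
V(x)=\sum_\pm\Big(\frac7{36}\,\frac1{(x-x_\pm)^2}+O_\e\big(|x-x_\pm|^{-4/3}\big)\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $R_*:=2L+K$, where $K$ will be fixed in Step 2, and apply Proposition \ref{prop:cont} with $K+2$. Until then we write $O_K$ when a constant depends on $K$.

\smallskip{\bf Step 1: the domain.}
Put $w:=g/c_1-1$. Then $w=O(\delta)$ for $|\zeta|\leq r_0$, and elsewhere
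\begin{equation}\label{w}
w=\delta e^\zeta+O(\delta^2e^{2R}/R)=e^{\zeta-2L}+O_K(1/L).
\end{equation}
Consider the convex cap $\{|\zeta|\leq R_*+1,\ \Re\zeta\geq2L-2\}$. Outside it $|w|<\frac12$. In the cap $\arg\zeta=O_K(L^{-1/2})$ and, by \eqref{w} and Cauchy's estimates, $\log w=\zeta-2L+O_K(1/L)$ in $C^1$ norm. So $\log w$ is a conformal coordinate in the cap, real on the real axis, and $|w|$ increases there along rays. The set $|w|=1$ is a curve
\[
\zeta(t)=2L+\im t+O_K(1/L),\qquad w(\zeta(t))=e^{\im t}.
\]
The zeros of $g$ are simple, and correspond to $t\in\pi+2\pi\bZ$. They cut this curve into \emph{arcs}. Since $\frac{\de}{\de t}|\zeta|=O_K(L^{-1/2})$, every arc which meets $|\zeta|\leq R_*$ is contained in $|\zeta|\leq R_*+1$.

Let $\cU:=\{\e\leq|\zeta|<R_*,\ |w|<1\}$. Every ray meets $\cU$ in a segment starting at $|\zeta|=\e$, and $\Re g>0$ in $\cU$. So $x-\tau$ is holomorphic in $\cU$ and continuous up to the boundary. The same holds with $R_*+1$ in place of $R_*$, which defines $x$ on the arcs. As $\Im\tau=\log(|\zeta|/\e)$ and $\Re\sqrt g>0$, the function $\Im x$ is strictly increasing along rays.

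\smallskip{\bf Step 2: the circular part of the boundary.}
On the ray of argument $\varphi$ we have $|x-\tau|\leq C\delta+C\int(\delta+|w|)\,\de R/R$. The remainder in \eqref{w} contributes $O_K(L^{-2})$. The term $\delta e^{R\cos\varphi}$ contributes $O(\e L)$ where $R\cos\varphi\leq L$. On the rest of the segment $R\geq L$, $\cos\varphi\geq\frac13$ and $\delta e^{R\cos\varphi}\leq2$, so its contribution is $O(1/L)$. Hence
\begin{equation}\label{xtau}
\big|\Im x-\log(|\zeta|/\e)\big|\leq C_0/L\quad\text{on }\overline\cU,
\end{equation}
with $C_0$ independent of $K$. Let $x(t)$ be the value of $x$ at $\zeta(t)$, on the branch for which $x(0)\in\im\bR$. By symmetry $x(-t)=-\overline{x(t)}$. Define $\theta$ and $\kappa$ by
\[
x(\pi)=:-\theta+\im\kappa .
\]
Fix $K:=6C_0+6$. Then \eqref{xtau} gives $|\kappa-\log(2L/\e)|\leq(C_0+1)/L$, which is the first formula in \eqref{kappatheta}. It also gives $\Im x>\kappa$ on $\overline\cU\cap\{|\zeta|=R_*\}$.

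\smallskip{\bf Step 3: ordering the zeros.}
The heights of neighboring zeros differ by less than the error in \eqref{xtau}, so we return to the exact system \eqref{ode}. Let $\fa:=-1/U$ and $W:=-UY$, so that $Y=\fa W$. For $|\fa|$ small and $|W|\leq3$,
\[
w=\frac1{F(\fa W)}-1-\frac{WF'(\fa W)}{c_1F(\fa W)}=W\Big(\frac1{c_1}+O(\fa)\Big).
\]
So $W$ is a holomorphic function of $(\fa,w)$ in a fixed polydisc $|\fa|<\fa_*$, $|w|<2$. By \eqref{ode},
\[
\im\pa_\tau\fa=-\fa\Big(\frac{c_1}F+c_2F\fa\Big),\qquad\im\pa_\tau\log W=\frac1\fa+\frac{c_1}F+c_2F\fa ,
\]
and therefore $\im\pa_\tau\log w=\fa^{-1}(1+O(\fa))$. Along the curve $w=e^{\im t}$ we obtain
\begin{equation}\label{tode}
\frac{\de x}{\de t}=-\fa\,A_1(\fa,e^{\im t})\sqrt{1+e^{\im t}},\qquad\frac{\de\fa}{\de t}=-\im\fa^2A_2(\fa,e^{\im t}).
\end{equation}
Here $A_1,A_2=1+O(|\fa|+\delta)$ are holomorphic in the polydisc and real for real arguments. By \eqref{gexp}, the solution given by the Stokes wave satisfies
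\begin{equation}\label{at}
1/\fa(t)=2L-1+\im t+O(1/L).
\end{equation}
For small $\fa_0\in\bC$, solve the second equation in \eqref{tode} with $\fa(0)=\fa_0$, and set
\[
\Psi(\fa_0):=\int_{-\pi}^\pi\fa\,A_1(\fa,e^{\im t})\sqrt{1+e^{\im t}}\,\de t .
\]
This function is holomorphic. Since $\sqrt{1+e^{\im t}}$ has average $1$, we have $\Psi(0)=0$ and $\Psi'=2\pi+O(|\fa_0|+\delta)$. If $\fa_0$ is real then $\fa(-t)=\overline{\fa(t)}$, so $\Psi(\fa_0)$ is real. It follows that $\Im\Psi(\fa_0)$ has the sign of $\Im\fa_0$. As \eqref{tode} is $2\pi$-periodic in $t$,
\[
x(2\pi n+\pi)-x(2\pi n-\pi)=-\Psi\big(\fa(2\pi n)\big).
\]
For $n\geq1$, \eqref{at} gives $\Im\fa(2\pi n)<0$. Thus the heights of the zeros $t=\pm\pi,\pm3\pi,\dots$ increase strictly with $|t|$. For $n=0$ we get $2\theta=\Psi(\fa(0))$, which is the second formula in \eqref{kappatheta}.

On an arc write $t=2\pi n+t'$ with $|t'|<\pi$. By \eqref{tode}--\eqref{at} and $t=O(\sqrt L)$,
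\[
2L\,\frac{\de\Im x}{\de t}=-\sqrt{2\cos(t'/2)}\,\big(\sin(t'/4)+O(L^{-1/2})\big).
\]
So $\Im x$ increases strictly for $t'\leq-\frac1{10}$ and decreases strictly for $t'\geq\frac1{10}$. Its variation in between is smaller than the initial increase. Hence its minimum on an arc is attained only at endpoints. With Step 2, this proves that $\Im x\geq\kappa$ on the whole outer boundary of $\cU$, with equality only at the two zeros $t=\pm\pi$.

\smallskip{\bf Step 4: conclusion.}
Let $\cV:=\cU\cap\{\Im x<\kappa\}$. The map $x:\cV\to\{0\leq\Im x<\kappa\}/2\pi\bZ$ is proper and locally biholomorphic, and it is one-to-one over the real axis. So it is a bijection, and $V$ is holomorphic in the strip. The closure of $\cV$ lies in $\cU$, except for the two zeros. Away from them $V$ is bounded and, by injectivity, $x$ stays away from $x_\pm$.

Near each of the two zeros, $g$ is a holomorphic function of $(x-x_\pm)^{2/3}$ with a simple zero. Thus $g^{-1/4}$ is $(x-x_\pm)^{-1/6}$ times a nonvanishing holomorphic function of $(x-x_\pm)^{2/3}$, and \eqref{xV} gives \eqref{Vsing}. Finally, $g$ is jointly analytic in $(\tau,\e)$ and the zeros are simple. So $x_\pm$ are real analytic in $\e$, and the bounds are locally uniform.
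\end{proof}

\section{Asymptotic expansion of the gaps $\gamma_p$}\label{sec:gaps}

It remains to compute the gaps of the Hill operator in two regimes.

\begin{prop}\label{prop:gaps}
For $\e\in(0,\e_0)$, as $p\to\infty$,
\begin{equation}\label{gaphigh}
\gamma_p=-\frac p\pi\,e^{-\kappa p}\big(\cos(\theta p)+O_\e(p^{-2/3})\big).
\end{equation}
For all $p\geq2$ with $2^p\delta\leq2$,
\begin{equation}\label{gaplow}
\gamma_p=\frac{p^2-1}4\,\frac{\e^{p+2}}{p!}\big(1-2^p\delta+O(2^p\delta/\sqrt p)\big).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:collapse}]
Inserting \eqref{gaphigh} and \eqref{gaplow} in Theorem \ref{thm:hill} gives \eqref{law} and \eqref{low}, because $\Omega/\pi=2/T$. This proves Theorem \ref{thm:main}. For large $p$, \eqref{low} shows that $\beta_p>0$ when $2^p\delta\leq1-C/\sqrt p$, and that $\beta_p<0$ when $2^p\delta=1+C/\sqrt p$. Since $\beta_p$ is continuous and $\cC_p=\{\beta_p=0\}$, Theorem \ref{thm:collapse}(ii) follows.

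By (F4) and \eqref{low}, we can decrease $\e_0$ so that $\cC_p$ is empty for $p<p_0$. For $p\geq p_0$, every zero of $\beta_p$ is a zero of one of the finitely many functions $\beta_p^N$. These are analytic on $(0,\e_0)$ by Lemma \ref{lem:an}. They satisfy \eqref{low}, so they are positive near $0$. After halving $\e_0$, every $\cC_p$ is therefore finite.

On $[\e_1,\e_2]$ the remainder in \eqref{law} is smaller than $\frac12$ for large $p$. Hence $\beta_p$ has the sign $(-1)^{j+1}$ wherever $p\theta(\e)=j\pi$, $j\in\bZ$, and the intermediate value theorem gives the stated number of zeros. The function $\theta$ is analytic, positive and tends to $0$ with $\e$, so it is constant on no interval. Thus $\bigcup_p\cC_p$ meets every interval.
\end{proof}

\noindent{\bf Proof of \eqref{gaphigh}.}
In this proof all constants may depend on $\e$, locally uniformly. Let $\sk:=(E_p^+)^{1/2}=\frac p2+O(p^{-2})$. For a solution of $-v''+Vv=\sk^2v$ write $v=v_1+v_2$ and $v'=\im\sk(v_1-v_2)$. With $\sigma_3:=\mathrm{diag}(1,-1)$,
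\begin{equation}\label{sys}
\binom{v_1}{v_2}'=\left[\im\sk\sigma_3+\frac V{2\im\sk}\begin{pmatrix}1&1\\-1&-1\end{pmatrix}\right]\binom{v_1}{v_2}.
\end{equation}
Let $\mathsf M$ be the propagator of \eqref{sys} from $x_*:=-\pi+\im(\kappa-1/\sk)$ to $x_*+2\pi$. We compute its entry $\mathsf M_{21}$ in two ways.

Split the horizontal path at $\Re x=0$. On the half which passes below $x_\pm$, replace $V$ by $\frac7{36}(x-x_\pm)^{-2}$. By \eqref{Vsing}, the integral of $|V|/\sk$ along the path is bounded, and the replacement changes the matrix in \eqref{sys} by $O(\sk^{-2/3})$ in $L^1$. By Gronwall's lemma the propagator changes by $O(\sk^{-2/3})$. In the variable $s:=\sk(x-x_\pm)$ the new equation is
\[
v_{ss}+\Big(1-\frac7{36s^2}\Big)v=0,\qquad\Im s=-1,
\]
and it is solved by $\sqrt s\,H^{(1)}_{2/3}(s)$ and $\sqrt s\,H^{(2)}_{2/3}(s)$. We use the asymptotics and the connection formula of the Hankel functions \cite[\S\S10.11, 10.17]{DLMF}. The solution asymptotic to $e^{-\im s}$ at $\Re s=-\infty$ keeps this form at $+\infty$. The one asymptotic to $e^{\im s}$ becomes $e^{\im s}+2\im\cos(\frac{2\pi}3)e^{-\im s}=e^{\im s}-\im e^{-\im s}$. Between the endpoints $s_1,s_2$ of a half, which have size $\sim\sk$, the propagator is therefore
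\[
e^{\im s_2\sigma_3}\begin{pmatrix}1&0\\-\im&1\end{pmatrix}e^{-\im s_1\sigma_3}+O(1/\sk).
\]
Multiplying the two propagators, and noting that $|e^{-2\im\sk x_*}e^{-2\sk\kappa}|=e^{-2}$, we obtain
\begin{equation}\label{M21a}
\begin{aligned}
(-1)^p\mathsf M_{21}&=-\im\sum_\pm e^{2\im\sk(x_\pm-x_*)}+O(p^{-2/3})\\
&=-2\im\,e^{-2\im\sk x_*}e^{-\kappa p}\big(\cos(\theta p)+O(p^{-2/3})\big).
\end{aligned}
\end{equation}

Next, let $\mathsf c(x;E)$ and $\mathsf s(x;E)$ be the even and odd solutions of $-v''+Vv=Ev$, with $\mathsf c(0)=\mathsf s'(0)=1$. At $E=E_p^+$ we have $\mathsf c(x+2\pi)=(-1)^p\mathsf c(x)$. Since the monodromy has determinant one, every solution satisfies
\[
(-1)^pv(x+2\pi)-v(x)=\chi\,(\mathsf cv'-\mathsf c'v)\,\mathsf c(x),\qquad\chi:=(-1)^p\mathsf s(2\pi;E_p^+).
\]
The Wronskian equals $2\im\sk(\mathsf c_2v_1-\mathsf c_1v_2)$. Hence $(-1)^p\mathsf M_{21}=2\im\sk\chi\,\mathsf c_2(x_*)^2$. On the path from $0$ to $-\pi$ and then vertically to $x_*$, the potential is bounded and $\Im x$ does not decrease. So the Volterra equation for $e^{\im\sk x}(\mathsf c_1,\mathsf c_2)$ has a kernel of size $O(1/\sk)$, and $\mathsf c_2(x_*)=\frac12e^{-\im\sk x_*}(1+O(1/\sk))$. Comparing with \eqref{M21a},
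\[
\chi=-\frac4\sk\,e^{-\kappa p}\big(\cos(\theta p)+O(p^{-2/3})\big).
\]
Finally, $\mathsf s(2\pi;E_p^-)=0$, and $\mathsf s(2\pi;E)=\sin(2\pi\sqrt E)/\sqrt E+O(1/|E|)$ for $|\Im\sqrt E|\leq1$. By Cauchy's estimates, $\pa_E\mathsf s(2\pi;E)=(-1)^p\pi\sk^{-2}(1+O(1/\sk))$ between $E_p^-$ and $E_p^+$. Thus $\chi=2\pi\gamma_p\sk^{-2}(1+O(1/\sk))$, and \eqref{gaphigh} follows.\qed

\medskip\noindent{\bf Proof of \eqref{gaplow}.}
The assumption $2^p\delta\leq2$ implies $p\leq3L+1$ and $\Lambda:=\delta e^{p/2}\leq2\delta^{1/4}$. In particular $p^8\Lambda$ is small. Let $g_n$ and $h_n$ be the Fourier coefficients in $\tau$ of the even functions $g$ and $1/g$. By \eqref{gexp}, for $\frac12\leq R\leq\frac p2+1$,
\[
1/g=1/c_1-\delta e^\zeta+\delta^2e^{2\zeta}+O(\delta^2e^{2R}/R).
\]
For $1\leq n\leq p$ we apply Cauchy's formula on $|\zeta|=n/2$, together with $(e/n)^n\leq C\sqrt n/n!$, and get
\begin{equation}\label{coef}
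g_n=\frac{\delta\e^n}{n!}\Big(1+O\Big(\frac{2^n\delta}{\sqrt n}\Big)\Big),\qquad h_n=-\frac{\delta\e^n}{n!}\Big(1-2^n\delta+O\Big(\frac{2^n\delta}{\sqrt n}\Big)\Big).
\end{equation}
Put $t_n:=|g_n|+|h_n|$. Cauchy's estimates on $|\zeta|=R+1$ give
\begin{equation}\label{wsum}
\sum_{n\neq0}t_n(R/\e)^{|n|}\leq CR\,\delta e^R,\qquad1\leq R\leq p/2 .
\end{equation}

We work with the operator $H$ of \eqref{H}. In the basis $e^{\im m\tau}$, $m\in\bZ_p$, its entries are $H_{mm'}=mm'h_{m-m'}-\frac14g_{m-m'}$. Its eigenvalues $\omega^\pm:=(E_p^\pm+q)/\ell^2$ are $\frac{p^2-1}4+O(p^2\delta)$. For $\omega$ in this range and $|m|\neq\frac p2$, we have $|H_{mm}-\omega|\geq\frac12|m^2-\frac{p^2}4|\geq(1+|m|)^2/(Cp)$. Eliminating these modes, we find
\begin{equation}\label{ompm}
\omega^\pm=H_{\frac p2\frac p2}+\tilde\alpha(\omega^\pm)\pm\tilde B(\omega^\pm),\qquad
\tilde B(\omega):=\sum_{j\geq1}\ \sum_{m_1,\dots,m_{j-1}}\frac{\prod_{i=1}^jH_{m_im_{i-1}}}{\prod_{i=1}^{j-1}(\omega-H_{m_im_i})}.
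\end{equation}
Here $m_0=-\frac p2$, $m_j=\frac p2$, $m_i\neq m_{i-1}$, and the intermediate modes differ from $\pm\frac p2$. The function $\tilde\alpha$ is the same sum with $m_0=m_j=\frac p2$. A path with $j$ steps contributes at most $Cp(Cp)^j\prod t_{m_i-m_{i-1}}$. By \eqref{wsum} with $R=1$, the series converge and $\tilde\alpha'=O(p^3\delta^2)=O(\delta)$.

We now estimate $\tilde B$. The paths with $j\geq3$ have total length at least $p$. Those with $j=2$ and $|m_1|>\frac p2$ have length at least $p+2$. By \eqref{wsum} with $R=p/2$, all these paths together contribute at most
\[
Cp^7\Lambda^3\Big(\frac{2\e}p\Big)^p\leq Cp^8\Lambda\,\frac{2^p\delta^2\e^p}{p!}\leq C\,\frac{2^p\delta^2\e^p}{p!}.
\]
By \eqref{coef}, the other paths with $j=2$ contribute at most
\[
Cp^2\,\frac{\delta^2\e^p}{p!}\sum_{n=1}^{p-1}\binom pn\frac{(1+|n-\frac p2|)^2}{n(p-n)}\leq Cp\,\frac{2^p\delta^2\e^p}{p!}.
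\]
Here we used $\binom pn\frac1{n(p-n)}\leq\frac4{p^2}\binom{p+2}{n+1}$ and the variance of the binomial distribution. The path with $j=1$ gives $-\frac{p^2}4h_p-\frac14g_p$. By \eqref{coef} we conclude that
\[
\tilde B=\frac{p^2-1}4\,\frac{\delta\e^p}{p!}\big(1-2^p\delta+O(2^p\delta/\sqrt p)\big).
\]
Subtracting the two equations in \eqref{ompm} gives $\gamma_p=\frac12\big(\tilde B(\omega^+)+\tilde B(\omega^-)\big)(1+O(\delta))$, which is \eqref{gaplow}.\qed

\begin{rmk}
The case $p=2$, where $R_2$ has the same order as $\gamma_2$, provides an independent check of the reduction. To leading order only $j=-2$ contributes to \eqref{schur}. There $\nu_{-2}=-\frac32$ and $d_{-2}=3$, so that
\[
B-B^0\approx\frac{\nu_{-2}\,d_{-2}}{\nu_{-2}+d_{-2}}\,S_{-2,1}S_{-2,-1}=-3\,S_{-2,1}S_{-2,-1}.
\]
By \eqref{limit}, $e^{\im\tau}\approx e^{\im u-\zeta}$ with $\zeta e^{-\zeta}\approx\e e^{-\im u}$. This gives $S_{-2,-1}\approx-\frac14\e$ and $S_{-2,1}\approx-\frac{27}{128}\e^3$. Since $\gamma_2\approx\frac38\e^4$, we find $\beta_2\approx\frac1{\sqrt3}\big(\frac38-\frac{81}{512}\big)\e^4=\frac{37\sqrt3}{512}\e^4$, the value obtained in \cite{BMV4}.
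\end{rmk}

\end{document}
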